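\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\sn}{\mathsf n}
\newcommand{\se}{\mathsf e}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{Soliton resolution into the radiation zone\\ for the BBM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite energy solution of the BBM equation converges as $t\to+\infty$, uniformly on the half-line $x>t/10$, to a finite or infinite sum of solitary waves. No smallness, decay or spectral assumption is made. This half-line contains the solitary waves of positive speed, the sound line $x=t$, and most of the cone filled by right-going radiation. The result applies in particular to collisions of any number of solitary waves with arbitrary speeds.

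The main argument is a monotonicity formula along sonic and subsonic rays which holds for solutions of any size. It is combined with an exact virial identity which characterizes the solitary waves.
\end{abstract}

\section{Introduction}
We study the large time behavior of general solutions of the Benjamin--Bona--Mahony equation (BBM)
\begin{equation}\label{BBM}
(1-\pd_x^2)\pd_tu+\pd_x(u+u^2)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
a model for long water waves going back to Peregrine \cite{Pe} and Benjamin, Bona and Mahony \cite{BBM}. Unlike the KdV equation, it is not integrable. It is an ordinary differential equation in $H^1(\R)$, and its solutions are global because they conserve
\[
N(u)=\int n,\quad n=\tfrac12(u^2+u_x^2),\qquad\qquad E(u)=\int e,\quad e=\tfrac12u^2+\tfrac13u^3 .
\]
Throughout, ``solution'' means real-valued $H^1$ solution.

\subsection{Solitary waves and linear waves}
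For $c>1$, equation \eqref{BBM} has the solitary waves (or solitons) $\varphi_c(x-ct-x_0)$, where
\[
\varphi_c(x)=\tfrac32(c-1)\sech^2\Big(\tfrac12\sqrt{\tfrac{c-1}{c}}\,x\Big).
\]
A linear wave with phase velocity $s=(1+\xi^2)^{-1}$ has group velocity $s(2s-1)\in[-\frac18,1]$. Thus the sound line $x=t$ separates the soliton zone from the radiation zone. One continuous increasing function describes both kinds of waves:
\begin{equation}\label{defs}
s(v)=\frac{1+\sqrt{1+8v}}{4}\quad(0<v\le1),\qquad
s(c)=\frac{E(\varphi_c)}{N(\varphi_c)}=\frac{c(4c+1)}{6c-1}\quad(c>1).
\end{equation}

The solitons are orbitally stable (Weinstein \cite{We}). They are also asymptotically stable on half-lines $x>\sigma t$ with $\sigma>1$, see Miller and Weinstein \cite{MW}, Mizumachi \cite{Mi}, El Dika \cite{Di} and Martel \cite{Ma}. Well-ordered sums of solitons are treated in \cite{DiMa}, and other powers in \cite{CDM}.

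\subsection{The problem and previous results}
The soliton resolution conjecture predicts that any solution eventually splits into solitons and a remainder of vanishing amplitude. The first test is a collision, for which the following is known.

\medskip
\noindent\textbf{Collision with a small soliton (Martel, Merle and Mizumachi \cite{MMM}).}
\emph{Let $c_1>1$ and let $c_2-1>0$ be small. The solution asymptotic to $\sum_{j=1,2}\varphi_{c_j}(x-c_jt)$ at $-\infty$ is, for large positive times, the sum of two solitons and a residue $w^+(t)$. This residue tends to zero in $H^1(x>\frac12(1+c_2)t)$, but not in $H^1(\R)$.}

\medskip
Nearly equal speeds are considered in \cite{MM2}. The asymptotic behavior of $w^+$ is left open in \cite[Remark 2]{MMM}. This question lies outside the scope of stability theory, whose monotonicity arguments require weights that travel faster than every linear wave.

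Little is known about the radiation, even for small data. Scattering of small solutions has been proved for nonlinearities of degree at least four \cite{Al,CZ,Mo}. For \eqref{BBM}, Kwak and Mu\~noz \cite{KM} proved decay of small solutions away from the cone $-t/8\le x\le t$. Alejo, Cortez, Kwak and Mu\~noz \cite{ACKM} proved decay for $|x-t|\lesssim\sqrt t/\log t$, assuming that the solution stays bounded in $L^1$.

\subsection{Soliton resolution for other models}
For one-way water wave models, resolution for large data has been obtained through integrability. See Eckhaus and Schuur \cite{ES} for KdV, and Gassot, G\'erard and Miller \cite{GGM} for Benjamin--Ono. Without integrability it is known for some energy-critical wave equations under symmetry, see for example \cite{DKM,JL}. These proofs use the finite speed of propagation, which \eqref{BBM} does not have.

\subsection{Main result}
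Set $v_*=\frac13(2-\sqrt3)=0.089\ldots$

\begin{theorem}\label{th}
Let $u$ be any solution of \eqref{BBM}. There exist $J\in\{0,1,\dots,\infty\}$, a sequence of $J$ speeds $c_1\ge c_2\ge\dots>1$ (tending to $1$ if $J=\infty$), positions $\rho_j(t)$ with
\[
\rho_j(t)/t\to c_j,\qquad \rho_j(t)-\rho_{j+1}(t)\to+\infty ,
\]
and integers $J(t)\le J$ with $J(t)\to J$, such that for all $v>v_*$,
\begin{equation}\label{main1}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j\le J(t)}\varphi_{c_j}(\cdot-\rho_j(t))\Big\|_{L^\infty(x>vt)}=0 .
\end{equation}
Moreover, for every $\sigma>1$ different from the $c_j$,
\begin{equation}\label{main2}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_j>\sigma}\varphi_{c_j}(\cdot-\rho_j(t))\Big\|_{H^1(x>\sigma t)}=0 .
\end{equation}
\end{theorem}

\begin{remark}
Every solution tends to zero uniformly for $t/10\le x\le t+o(t)$. The convergence holds for all times, with no exceptional set. In particular, a nonzero solution which is time-periodic up to translation, with mean speed larger than $v_*$, is a soliton.
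\end{remark}

\begin{remark}
Theorem \ref{th} applies to collisions with arbitrary speeds. In the situation of \cite{MMM}, it shows that on $x>t/10$ the residue $w^+$ is a (possibly empty) sum of slower solitons, plus a term which tends to zero uniformly.
\end{remark}

\begin{remark}
We prove nothing for $x\le v_*t$. That region contains the short waves, and also the solitary waves of negative speed, so \eqref{main1} cannot hold as written on the whole line. The value $v_*$ comes from Claim \ref{large} and is probably not optimal. We obtain no rate, and we do not assert that $J$ is finite or that the speeds are distinct.
\end{remark}

We follow the general scheme of Martel and Merle \cite{MM1}: monotonicity, passage to a limit solution, and rigidity. Here each step has to be carried out far from the solitons.

In Section \ref{S2}, we show that for $v_*<v\le1$ the quantity $E-s(v)N$ crosses rays of speed $v$ from left to right only, up to small errors. Comparing the transport of two invariants is an idea of Tao \cite{Ta} for the defocusing generalized KdV equation. In our focusing case the sign is obtained by adding two corrections. One is an interaction functional in the spirit of \cite{PV,Do}. The other is a truncation of $\int u_x^3$, a quantity familiar from wave breaking \cite{CE}. Windows which widen in time appear in \cite{Na,ACKM}.

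In Section \ref{S3}, an exact identity gives a Liouville theorem at supersonic speeds. In Section \ref{S4}, we deduce that the localized invariants converge along every ray of speed $v>v_*$. The limit solutions are classified in Section \ref{S5}, and Theorem \ref{th} is proved in Section \ref{S6}. Two pointwise inequalities are proved in Appendices \ref{SA} and \ref{SB}.

\section{Monotonicity properties in the radiation zone}\label{S2}

\subsection{Notation}
The constants $C,\gamma>0$ may change from line to line. Unless otherwise stated, they depend only on a bound for $N(u)$ and on the speed under consideration. Let $K=\frac12e^{-|x|}$ and $W=K*(u+u^2)$. Then
\begin{equation}\label{ode}
u_t+W_x=0,\qquad u_{xt}=u+u^2-W ,
\end{equation}
\[
n_t+\pd_xF_n=e_t+\pd_xF_e=0,\qquad F_n=uW-e,\qquad F_e=\tfrac12(W^2-W_x^2).
\]
We shall use the bounds
\[
|W|+|W_x|\le CK*|u|,\qquad u^2\le CK*n,\qquad |e|\le Cn,\qquad |F_n|+|F_e|\le CK*n .
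\]
By Ascoli's theorem and uniqueness, the flow is weakly continuous. That is, if $u_k(0)\rightharpoonup\tilde u(0)$ in $H^1$, then $u_k(t)\rightharpoonup\tilde u(t)$ for all $t$, and $u_k$, $W_k$, $\pd_xW_k$ converge locally uniformly on $\R^2$. The equation is invariant under $(t,x)\mapsto(-t,-x)$.

Let $\psi(x)=\frac8{3\pi}\int_{-\infty}^x(1+y^2)^{-3}dy$, so that $\psi(-x)=1-\psi(x)$. For $\la\ge1$ set
\[
(\cN,\cE)(t,y,\la)=\int\psi\Big(\frac{x-y}\la\Big)(n,e)(t,x)\,dx,\qquad P_v=\cE-s(v)\cN .
\]
These functions are bounded and $C/\la$-Lipschitz in $(t,y)$. Given a ray $y(t)$ and a width $\la(t)$, we write
\[
Z=\frac{x-y(t)}{\la(t)},\qquad g=\frac{\psi'(Z)}{\la(t)} .
\]

\subsection{Change of frame}\label{S22}
Let $v\in(v_*,1]$, $s=s(v)$ and $\ka=\frac1s-1$. Then $v=(1-\ka)/(1+\ka)^2$, and $v>v_*$ means $0\le\ka<\sqrt3-1$. Write $u(t,x)=s\,\bar u(st,x-st)$ and drop the bar. Rays of speed $v$ become rays of speed $\nu=-2\ka/(1+\ka)$. With
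\[
z=K*\big((1+\ka)u+u^2\big)\ge-\tfrac14(1+\ka)^2,\qquad \zeta=z-u,\qquad p=z_x,
\]
the equation becomes
\begin{equation}\label{frame}
u_t+\zeta_x=0,\qquad p_x=\zeta-\ka u-u^2 .
\end{equation}
The density $e-sn$ becomes $s^3h$, where $h=\frac\ka2u^2+\frac13u^3-\frac12u_x^2$. In the new variables, the fluxes of $n$ and $h$ are
\[
f=u\zeta-\tfrac12u_x^2-\tfrac\ka2u^2-\tfrac13u^3\qquad\text{and}\qquad\tfrac12(\zeta^2-p^2+u_x^2).
\]
Let $\cJ=\frac12(\zeta^2-p^2+u_x^2)-\nu h$ and $\alpha=3+\ka$. From \eqref{frame} and $u_x=p-\zeta_x$ we get
\begin{align}
2h&=u\zeta+u_x\zeta_x-\tfrac13u^3-(up)_x,\label{h}\\
f-\nu n&=u\zeta+\tfrac{1-\ka}{1+\ka}h-\tfrac2{3(1+\ka)}u^3,\label{f}\\
2(1+\ka)\cJ&=I-2\big((\zeta+\ka u)p\big)_x,\qquad I=\alpha\zeta^2+(1-\ka)\zeta_x^2-2u^2\zeta-\tfrac23\ka u^3 .\label{I}
\end{align}
We measure the dissipation by
\[
D=\zeta^2+\zeta_x^2+u^4+p^4 .
\]
Its quadratic part vanishes on linear waves of group velocity $v$, so the quartic terms are essential. By \eqref{h} and \eqref{f}, for any bounded Lipschitz function $\phi$,
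\begin{equation}\label{CS}
\Big|\int\phi h\Big|+\Big|\int\phi(f-\nu n)\Big|\le C\Big(\int\phi^2D\Big)^{1/2}+C\|\phi_x\|_{L^\infty}.
\end{equation}
Along a ray of speed $\nu$,
\begin{equation}\label{dP}
\frac d{dt}\int\psi(Z)h=\int g\cJ-\la'\int Zgh .
\end{equation}

\subsection{Monotonicity for solutions of any size}

\begin{proposition}\label{mono}
Let $v_*<v\le1$, let $y(t)$ be a ray of speed $v$, and let $\la(t)\ge1$ satisfy $|\la'|\le1$. For $t_1<t_2$,
\[
\Big[P_v(t,y(t),\la(t))\Big]_{t_1}^{t_2}\ge\gamma\int_{t_1}^{t_2}\!\!\int gD-C\sum_{i=1,2}\la(t_i)^{-1/2}-C\int_{t_1}^{t_2}\Big(\frac1{\la^2}+\frac{\la'^2}\la\Big)dt .
\]
The constants are locally uniform for $v\in(v_*,1)$.
\end{proposition}

Only a bound on $|\la'|$ is used, so the change of frame affects only the constants. The algebraic part of the proof is the following claim, proved in Appendix \ref{SA}.

\begin{claim}\label{large}
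Let $0\le\ka<\sqrt3-1$. There exist $\theta,L>0$ and a $C^1$ function $S=S(u,z,p)$, with $|S|\le C(u^2+z^2+p^2)$, such that
\[
R=I+\theta\big(2n\zeta-2uf-\min(u_x^2,L^2)\,p_x\big)+\pd_xS
\]
satisfies $u^4\le CR$ and $D\le C(R+p^4)$. The constants are locally uniform for $\ka>0$.
\end{claim}

\begin{proof}[Proof of Proposition \ref{mono}]
Let $\Delta(t)=\int gD$. By \eqref{I}, \eqref{CS} and \eqref{dP},
\begin{equation}\label{m1}
2(1+\ka)\frac d{dt}\int\psi(Z)h=\int gI+O\big(|\la'|\la^{-1/2}\Delta^{1/2}+\la^{-2}\big).
\end{equation}
Let $\Phi(a)=\int_0^a\min(b^2,L^2)\,db$, so that $|\Phi(a)|\le La^2$. Since $(\pd_t-\pd_x)u_x=-p_x$,
\begin{equation}\label{m2}
\frac d{dt}\int g\Phi(u_x)=-\int g\min(u_x^2,L^2)\,p_x+O(\la^{-2}).
\end{equation}

Next, fix $\chi$ smooth on $[0,1]$ with $\chi(0)=1$ and $\chi(1)=0$, and set
\[
U(x)=\int_0^\la\chi(x'/\la)\,u(x+x')\,dx'.
\]
Denote by $[F]$ any average $\la^{-1}\int_0^\la\tilde\chi(x'/\la)F(x+x')\,dx'$, where $\tilde\chi$ is a fixed smooth function. Then
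\[
U=\la[u],\qquad U_x=-u+[u],\qquad U_t=\zeta+[\zeta]+\la'[u],
\]
and by the Cauchy--Schwarz inequality,
\[
|[u]|\le C\la^{-1/2},\qquad g\,|[\zeta]|\le C\la^{-1}\Delta^{1/2}.
\]
Since $|g_x|\le Cg/\la$ and $g_t=-\nu g_x+O(|\la'|g/\la)$, we obtain
\[
\frac d{dt}\int gUn=\int g(n\zeta-uf)+\int g[u]f+\int\la g_x[u](f-\nu n)+O\big(\la^{-1}\Delta^{1/2}+|\la'|\la^{-3/2}\big).
\]
The two integrals containing $[u]$ are $O(\la^{-1}\Delta^{1/2}+\la^{-2})$. For $\ka>0$, this holds because \eqref{frame} gives $\ka[u]=[\zeta]+O(\la^{-1})$. For $\ka=0$ we have $\nu=0$, and we apply \eqref{CS} to $\phi=g[u]$ and $\phi=\la g_x[u]$. Both satisfy $\phi^2\le C\la^{-2}g$ and $|\phi_x|\le C\la^{-2}$.

Together with \eqref{m1} and \eqref{m2}, this shows that
\[
\mathcal F=2(1+\ka)\int\psi(Z)h+\theta\int g\big(2Un+\Phi(u_x)\big)
\]
satisfies, for any $\ep>0$,
\[
\mathcal F'\ge\int gR-\ep\Delta-C_\ep\big(\la^{-2}+\la'^2/\la\big).
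\]
Now $p^4\le CK*u^4$ and $K*g\le Cg$, so $\int gp^4\le C\int gu^4$. Hence Claim \ref{large} gives $\Delta\le C\int gR$. The second term of $\mathcal F$ is $O(\la^{-1/2})$, and the proposition follows by integration.
\end{proof}

\subsection{A refined estimate}
The errors in Proposition \ref{mono} are too large to prove rigidity. They can be reduced, at the price of a term supported where the solution is not small. Let
\[
\cA=\{(t,x):|u|+|z|+|p|\ge\delta_*\}.
\]
Set $\tilde D=D$ if $\ka>0$, and $\tilde D=D+|p|^{8/3}$ if $\ka=0$. The next claim, proved in Appendix \ref{SB}, fixes $\delta_*$.

\begin{claim}\label{small}
There exist $\delta_*>0$ and a $C^1$ function $S=S(z,p)$, with $|S|\le C\tilde D^{3/4}$, such that $I+\pd_xS\ge\gamma\tilde D-C\mathbf 1_\cA$.
\end{claim}

\begin{lemma}\label{refined}
Let $\la(t)=(\Lambda^2+|t|)^{1/2}$ with $\Lambda\ge1$. Along any ray of speed $\nu$,
\[
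\frac d{dt}\int\psi(Z)h\ge\gamma\int gD-C\int g\mathbf 1_\cA-C\la^{-4}.
\]
\end{lemma}

\begin{proof}
By \eqref{I},
\[
2(1+\ka)\cJ=(I+\pd_xS)-\pd_x\big(S+2(1-\ka)\zeta p\big)-\ka\,\pd_x^2(z^2).
\]
Insert this and \eqref{h} in \eqref{dP}, and integrate by parts. Since $|\la'|\le1/\la$, all terms other than $I+\pd_xS$ contribute at most
\[
C\int g\Big(\frac{1+|Z|}\la\tilde D^{3/4}+\frac1{\la^2}\tilde D^{1/2}+\frac{|Z|}\la\zeta_x^2\Big)\le\ep\int g\tilde D+\frac{C_\ep}{\la^4}\int(1+Z^4)\,g\,(1+\zeta_x^2).
\]
The last integral is bounded, and Claim \ref{small} concludes the proof.
\end{proof}

\section{A Liouville theorem at supersonic speeds}\label{S3}
We return to the original variables. We say that a solution \emph{travels at speed $c$} if
\begin{equation}\label{travel}
\lim_{t\to\pm\infty}\int_{|x-ct|>\ep|t|}n(t,x)\,dx=0\qquad\text{for all }\ep>0 .
\end{equation}

\begin{proposition}\label{liouville}
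A nonzero solution which travels at speed $c>1$ is a soliton $\varphi_c(x-ct-x_0)$.
\end{proposition}

\subsection{An exact virial identity}
For $a\in(0,1)$, let $\beta=a^2$ and $c_a=1/(1-a^2)$. As in \cite{MMM}, write
\[
u(t,x)=(c_a-1)\,\bar u\big(a^3c_at,\,a(x-c_at)\big).
\]
Dropping the bar, we get
\begin{equation}\label{scaled}
u_t+\omega_x=0,\qquad\omega-\beta\omega_{xx}=u_{xx}-u+u^2 .
\end{equation}
In this section $U=\int_x^\infty u$, so that $U_x=-u$ and $U_t=\omega$. We write $\langle F\rangle=\int e^xF\,dx$.

\begin{lemma}\label{virial}
Let $u$ solve \eqref{scaled}, with $u(0)$ and $e^{x/2}u(0)$ in $H^1$. Then
\[
G=\big\langle(3-\beta)u^2+4\beta u_x^2-\tfrac23\beta u^3-2\beta Uu^2-\tfrac{1-\beta}3U^3\big\rangle
\]
satisfies
\begin{equation}\label{dG}
-\frac{dG}{dt}=\Big\langle\big(Uu-3(u+u_x)-\beta(\omega+\omega_x)\big)^2+\beta(3-\beta)\omega^2\Big\rangle .
\end{equation}
\end{lemma}

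For $\beta=0$, the vanishing of the square is the derivative of the B\"acklund relation between zero and the KdV soliton \cite{WE}.

\begin{proof}
The equation is an ordinary differential equation in $H^1\cap e^{-x/2}H^1$, on which $G$ and the right-hand side of \eqref{dG} are continuous. So we may assume that $u$ is smooth and decaying. We use $\langle F_x\rangle=-\langle F\rangle$ and $\langle2Uuu_x\rangle=\langle u^3-Uu^2\rangle$. Multiplying the second equation of \eqref{scaled} by $e^x(u+u_x)$, $e^xU^2$ and $e^x(\omega-\omega_x)$ gives, respectively,
\begin{align*}
\tfrac d{dt}\langle(1-\beta)u^2+\beta u_x^2\rangle&=\langle-3u_x^2+\tfrac43u^3-2\beta u_x\omega_x\rangle,\\
\tfrac d{dt}\langle\tfrac{1-\beta}3U^3\rangle&=\langle U^2u^2-3Uu^2+u^3+2\beta Uu(\omega_x-\omega)\rangle,\\
\tfrac d{dt}\langle2u^2+u_x^2-\tfrac23u^3\rangle&=\langle2u^2\omega-(3-\beta)\omega^2-\beta\omega_x^2\rangle .
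\end{align*}
Also $\frac d{dt}\langle Uu^2\rangle=\langle u^2\omega-2Uu\omega_x\rangle$. Add these four identities with coefficients $3$, $-1$, $\beta$, $-2\beta$. With $\Theta=3u+\beta\omega$, the result is
\[
-G'=\big\langle U^2u^2-2Uu(\Theta+\Theta_x)+\Theta_x^2+\beta(3-\beta)\omega^2\big\rangle .
\]
This is \eqref{dG}, because $\langle\Theta_x^2\rangle=\langle(\Theta+\Theta_x)^2\rangle$.
\end{proof}

\subsection{Proof of Proposition \ref{liouville}}
In this proof the constants may depend on $u$. Let $a_0=\sqrt{(c-1)/c}$, so that $c_{a_0}=c$.

\emph{Step 1. Decay on the right.} We claim that for $a$ close to $a_0$ and all small $\ep>0$,
\begin{equation}\label{decay}
\int e^{ax}n(t,x)\,dx\le C_\ep\,e^{a(ct+2\ep|t|)},\qquad t\in\R .
\end{equation}
Since $W_{xx}=W-u-u^2$,
\begin{equation}\label{kato}
n-F_n=(W-u)^2+W_x^2+\tfrac12u_x^2+u^2(\tfrac13u-W)-\tfrac12(W^2)_{xx}.
\end{equation}
Let $\phi(x)=(1+e^{-ax})^{-1}$, which satisfies $|\phi'''|\le a^2\phi'$. For $\sigma$ close to $c$ and $a$ close to $a_0$,
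\[
\tfrac{\sigma-1}2u^2+(W-u)^2\ge\tfrac{\sigma-1}{\sigma+1}W^2\qquad\text{and}\qquad\tfrac{\sigma-1}{\sigma+1}>\tfrac{a^2}2 .
\]
So the quadratic terms in $\int\phi'(\sigma n-F_n)$ are positive definite, and they absorb the cubic terms wherever $|u|\le\delta$, for some $\delta>0$. By \eqref{travel}, the set $\{|u|\ge\delta\}$ is contained in $\{x\le ct+\ep|t|+C_\ep\}$. Therefore
\[
\frac d{dt}\int\phi(x-\sigma t-y)\,n\le C_\ep\,e^{a(ct+\ep|t|-\sigma t-y)} .
\]
For $t\le0$, take $\sigma=c-2\ep$ and integrate from $-\infty$, where the weighted integral tends to zero by \eqref{travel}. Multiply by $e^{ay}$ and let $y\to+\infty$ to get \eqref{decay}. For $t\ge0$, do the same with $\sigma=c+2\ep$, starting from $t=0$.

\emph{Step 2. Varying the exponent.} Write the right-hand side of \eqref{decay} as $e^{a\bar x}$. By the Cauchy--Schwarz inequality,
\[
|U|\le Ce^{-a(x-\bar x)/2}\quad(x\ge\bar x),\qquad|U|\le C(1+\bar x-x)^{1/2}\quad(x\le\bar x).
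\]
Hence the functional $G_a$ of Lemma \ref{virial}, as a function of the original time, satisfies
\[
|G_a(t)|\le C_\ep\,e^{a((c-c_a)t+2\ep|t|)} .
\]
It is nonincreasing. If $a>a_0$, it tends to $0$ at $+\infty$, so $G_a\ge0$. If $a<a_0$, it tends to $0$ at $-\infty$, so $G_a\le0$. For fixed $t$, $G_a(t)$ is continuous in $a$. Thus $G_{a_0}\equiv0$, and \eqref{dG} gives $\omega\equiv0$. By \eqref{scaled}, $u$ is a travelling wave of speed $c$, hence a soliton. \qed

\section{Convergence of the localized invariants}\label{S4}

\subsection{Monotonicity along supersonic rays}
Fix $c>1$ and $s=s(c)>1$. The flux of $e-sn$ across a ray of speed $c$ is
\begin{align*}
\cJ_c&=F_e-sF_n-c(e-sn)\\
&=\cJ_1+(s-1)(n-F_n)+(c-1)(n-e)+(s-1)(c-1)n ,
\end{align*}
where $\cJ_1$ is the flux in \eqref{I} with $\ka=0$. By \eqref{I} and \eqref{kato},
\begin{equation}\label{Jc}
\cJ_c=\cQ+u^2\ell+\pd_xS .
\end{equation}
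Here $\cQ$ is a positive definite quadratic form in $(u,u_x,W,W_x)$, $\ell$ is linear in $(u,W)$, and $S$ is quadratic in $(u,W,W_x)$. We first show that this flux is nonnegative on average.

\begin{lemma}\label{average}
Let $u_k$ be solutions bounded in $H^1$, and let $T_k\to\infty$. Let $w_k(t,x)\ge0$ be uniformly bounded, with $\|\nabla w_k\|_{L^\infty}\to0$. For a density $F$, set
\[
M_k(F)=\frac1{T_k}\int_0^{T_k}\!\!\int w_kF(u_k)\,dx\,dt .
\]
Then $\liminf M_k(\cQ+u^2\ell)\ge0$. If $M_k(\cQ+u^2\ell)\to0$, then $M_k(e-sn)\to0$.
\end{lemma}

\begin{proof}
We pass freely to subsequences.

\emph{Step 1. An invariant measure.} Let $\mathcal X$ be a closed ball of $H^1$ containing the $u_k(t)$, with its compact weak topology. On $\mathcal X\setminus\{0\}$ consider
\[
\mu_k=\frac1{T_k}\int_0^{T_k}\!\!\int w_k(t,x)\,\delta_{u_k(t,x+\cdot)}\,dx\,dt .
\]
The function $u\mapsto\int Ku^2$ is continuous and positive there. So the set of $x$ for which $u_k(t,x+\cdot)$ lies in a given compact set has uniformly bounded measure. It follows that $\mu_k$ has a vague limit $\mu$, which is invariant under the flow and under translations.

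For $u\ne0$ and $0<\vartheta<1$, define $X_\vartheta(u)$ by $\int\psi(x-X_\vartheta)\,n=\vartheta N(u)$. Translations identify $\mathcal X\setminus\{0\}$ with $\mathcal Y\times\R$, where $\mathcal Y=\{X_{1/2}=0\}$. Then $\mu=\pi\otimes dx$, and $\pi$ is invariant under the recentred flow on $\mathcal Y$. Define the defect of a density $F$ by
\[
d(F)=\lim M_k(F)-\int_{\mathcal Y}\Big(\int_\R F\,dx\Big)d\pi=\lim\int\bar F\,d\mu_k-\int\bar F\,d\mu,\qquad\bar F=\int_0^1F\,dx .
\]
If $F$ is a nonnegative quadratic form in $(u,u_x,W,W_x)$, then $\bar F$ is nonnegative and lower semicontinuous, so $d(F)\ge0$. In particular $\int N\,d\pi<\infty$, and $\pi$ is finite on each invariant set $\{N\ge\ep\}$. If $F=u^2\ell$ or $F=u^3$, then $\bar F$ is continuous and is $o(\int_0^1u^2)$ as $u\rightharpoonup0$, so $d(F)=0$. Consequently
\begin{equation}\label{defect}
d(\cQ+u^2\ell)\ge\gamma\,d(n),\qquad|d(e-sn)|\le C\,d(n).
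\end{equation}

\emph{Step 2. Typical solutions.} Along the flow,
\[
\dot X_\vartheta=\frac{\int\psi'(x-X_\vartheta)F_n}{\int\psi'(x-X_\vartheta)\,n},
\]
which is a bounded function on $\mathcal Y$. By Birkhoff's theorem, for $\pi$-almost every initial datum and every rational $\vartheta$, the ratio $X_\vartheta(t)/t$ has a common limit at $\pm\infty$. By Poincar\'e recurrence, applied to $X_\vartheta-X_{1/2}$, this limit $c'$ does not depend on $\vartheta$. Thus the solution travels at speed $c'$.

Test the conservation laws against $\chi(x/T)$, where $\chi$ is smooth, compactly supported, and equal to $x$ for $|x|\le|c'|+1$. This gives
\begin{equation}\label{meanflux}
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int\cJ_c=(c'-c)(E-sN).
\end{equation}
We distinguish three cases.
\begin{itemize}
\item If $c'>1$, the solution is a soliton by Proposition \ref{liouville}. Then \eqref{meanflux} equals $(c'-c)(s(c')-s(c))N$, which is positive unless $c'=c$.
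\item If $c'<1$, apply Proposition \ref{mono} on $[-T,T]$ with $y(t)=t$ and $\la=T^{2/3}$. As $T\to\infty$ we get $E\le N$. So \eqref{meanflux} is positive.
\item If $c'=1$, the same proposition with $\la=\ep T$ gives $\int_0^T\int_{|x-t|<\ep T}u^4\le C\ep T$ for large $T$. So the time average of $\int u^4$ is zero. Since $\int u^4>0$ on $\mathcal Y$, this happens only on a $\pi$-null set.
\end{itemize}
By Birkhoff's theorem again, $\int(\int\cJ_c\,dx)\,d\pi\ge0$, with equality only if $E=sN$ holds $\pi$-almost everywhere. With \eqref{Jc} and \eqref{defect}, this proves the lemma.
\end{proof}

The next lemma turns this into exact monotonicity, under a nondegeneracy condition on the nearest waves. We omit the argument $\la$.

\begin{lemma}\label{step}
There exists $\delta_0>0$ such that, for all $0<\delta\le\delta_0$ and $\eta>0$, there exist $T,\la_0>0$ with the following property. Let $\la\ge\la_0$, and let $(t,y)$ be such that, for all $y'$,
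\begin{equation}\label{nondeg}
|\cN(t,y')-\cN(t,y)|=\delta\quad\Longrightarrow\quad|P_c(t,y')-P_c(t,y)|\ge\eta .
\end{equation}
Then $P_c(t-T,y-cT)\le P_c(t,y)\le P_c(t+T,y+cT)$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove the second inequality with $(t,y)=(0,0)$. Suppose that it fails along a sequence with $T\to\infty$ and $\la\ge T^2$. Let $Z=(x-ct)/\la$. By \eqref{Jc},
\begin{equation}\label{neg}
\int_0^T\!\!\int\psi'(Z)\Big(\big(1-\tfrac C\la\big)\cQ+u^2\ell\Big)<0 .
\end{equation}
The integrand is nonnegative where $|u|\le\delta_1$, for a fixed $\delta_1>0$. Among the points with $0\le t\le T$ and $|u|\ge\delta_1$, choose one where $|Z|$ is smallest, and let $Z_*$ be the value of $Z$ there. We treat $Z_*\ge0$; the other case is identical. By minimality, \eqref{neg} remains true with $\psi'(Z)$ replaced by
\[
w=\min\big(1,\psi'(Z)/\psi'(Z_*)\big).
\]
For this weight, therefore, $\limsup M_k(\cQ+u^2\ell)\le0$.

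For $0<b\le Z_*+1$, let $\tilde w=\psi(Z)-\psi(Z-b)$. Then $\tilde w\le C_0w$ with an absolute constant. Indeed, $w\ge\gamma$ for $|Z|\le2(Z_*+1)$, and elsewhere $\tilde w\le C(Z_*+1)\psi'(Z)\le Cw$.

The quantities $\int\tilde wn$ and $\int\tilde we$ vary by $O(T/\la)$ on $[0,T]$. For $b=Z_*+1$ we have $\tilde w\ge\gamma$ near the chosen point, so $\int\tilde wn\ge\gamma\delta_1^2$ on $[0,T]$. This lower bound defines $\delta_0$. We can thus choose $b$ so that $\int\tilde wn=\delta$ at $t=0$. By \eqref{nondeg}, the average of $\int\tilde w(e-sn)$ over $[0,T]$ has modulus at least $\eta-o(1)$.

On the other hand, apply Lemma \ref{average} to the weights $\tilde w$ and $C_0w-\tilde w$. It shows that $M_k(\cQ+u^2\ell)\to0$ for the weight $\tilde w$, and hence that this average tends to zero. This is a contradiction.
\end{proof}

\subsection{Limits along rays}
Fix a solution $u$. Let $\cC_\la\subset\R^2$ be the set of limits of $(\cN,\cE)(t_k,y_k,\la)$ with $t_k\to+\infty$ and $y_k\in\R$. Set
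\[
\cC=\bigcap_{\Lambda\ge1}\overline{\bigcup_{\la\ge\Lambda}\cC_\la},\qquad\Gamma(s)=\max_{(\sn,\se)\in\cC}(\se-s\,\sn).
\]
The set $\cC$ is compact and contains $(0,0)$ and $(N,E)$. For $\la$ large and then $t$ large, all points $(\cN,\cE)(t,y,\la)$ are close to $\cC$.

Call $c>1$ \emph{regular} if the maximizer for $s=s(c)$ is unique, and denote it by $A(c)=(\sn(c),\se(c))$. Since $\Gamma$ is convex, all but countably many $c$ are regular. On the regular set, $\sn$ is nonincreasing and $A$ is continuous. At any $c>1$, the one-sided limits $A(c\pm)$ exist and are maximizers for $s(c)$.

\begin{proposition}\label{limits}
For regular $c$,
\begin{equation}\label{reg}
\lim_{t\to+\infty}\int_{x>ct}(n,e)\,dx=A(c).
\end{equation}
For every $v>v_*$, there exists $L_v\in\R$ such that
\begin{equation}\label{star}
\lim_{\la\to\infty}\ \limsup_{t\to+\infty,\ y/t\to v}|P_v(t,y,\la)-L_v|=0 .
\end{equation}
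\end{proposition}

\begin{proof}
\emph{Step 1. Regular speeds.} Let $c$ be regular, $\Gamma=\Gamma(s(c))$ and $0<\delta\le\delta_0$. By uniqueness of the maximizer, there is an arbitrarily small $\eta>0$ such that, for $\la$ large and then $t$ large,
\[
P_c(t,y,\la)\ge\Gamma-3\eta\quad\Longrightarrow\quad|\cN(t,y,\la)-\sn(c)|<\delta/2 .
\]
Hence \eqref{nondeg} holds wherever $P_c\ge\Gamma-\eta$. By the definition of $\cC$, there is such a point $(t_0,y_0,\la)$ with $\la$ and $t_0$ as large as needed. Iterating Lemma \ref{step}, we get $P_c\ge\Gamma-2\eta$ and $|\cN-\sn(c)|<\delta$ on the whole forward ray of speed $c$ from this point. As $\delta$ is arbitrary,
\[
\limsup_{t\to+\infty}\int_{x>\sigma t}n\le\sn(c)\le\liminf_{t\to+\infty}\int_{x>\sigma't}n\qquad\text{for }\sigma'<c<\sigma .
\]
Apply this at neighboring regular speeds. By continuity of $\sn$, we find that $\limsup_t\int_{|x-ct|<\ep t}n$ tends to zero with $\ep$. So for any fixed $\la$, the difference $(\cN,\cE)(t,y,\la)-\int_{x>ct}(n,e)$ tends to zero when $y/t\to c$. Comparing with the ray above, we obtain \eqref{reg}, and also
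\begin{equation}\label{reg2}
(\cN,\cE)(t,y,\la)\to A(c)\qquad\text{as }t\to+\infty,\ y/t\to c .
\end{equation}

\emph{Step 2. Arbitrary $c>1$.} Let $\cC'$ be the part of $\cC$ where $\sn(c+)\le\sn\le\sn(c-)$. By \eqref{reg2} and the monotonicity of $\cN$ in $y$, it is enough to show that $\se-s(c)\sn=\Gamma(s(c))$ on $\cC'$.

Since $|e|\le Cn$, \eqref{reg2} implies $|\se-\se(\sigma)|\le C|\sn-\sn(\sigma)|$ on $\cC$, for all regular $\sigma$. So the only points of $\cC'$ with $\sn=\sn(c\pm)$ are the maximizers $A(c\pm)$.

Suppose the assertion is false. Then there is $\sigma\ne c$, close to $c$, such that $\se-s(\sigma)\sn$ has a unique \emph{minimizer} $(\sn_0,\se_0)$ on $\cC'$, and $\sn(c+)<\sn_0<\sn(c-)$. Let $\Gamma_0$ be the minimum, and fix $\delta$ small. For some $\eta>0$, for $\la$ large and then $t$ large,
\[
|\cN-\sn_0|\le2\delta\ \text{ and }\ P_\sigma\le\Gamma_0+3\eta\quad\Longrightarrow\quad|\cN-\sn_0|<\delta/2 .
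\]
For a suitable large $\la$, there are points $(t_k,y_k)$ with $t_k\to\infty$ at which $|\cN-\sn_0|<\delta/2$ and $P_\sigma\le\Gamma_0+\eta$. Iterate Lemma \ref{step} backward from $(t_k,y_k)$ with speed $\sigma$. At each step $\cN$ changes by at most $CT/\la<\delta/2$, so both inequalities persist. Hence $|\cN-\sn_0|<\delta$ on the ray $y(t)$, for $t_k/2\le t\le t_k$. By \eqref{reg2}, this forces $y(t)/t\to c$ at both $t=t_k$ and $t=t_k/2$. This is impossible for a ray of speed $\sigma\ne c$.

\emph{Step 3. The case $v_*<v<1$.} Let $L^+$ and $L^-$ be the upper and lower limits of $P_v$, taken in the order of \eqref{star}. Choose a point $(t_1,y_1,\la_1)$ where $P_v$ is close to $L^+$. Then choose a much later point $(t_2,y_2,\la_2)$ where $P_v$ is close to $L^-$ and $y_2/t_2$ is close to $v$. Here $\la_1,\la_2$ are large and fixed before $t_2$. The segment joining the two points has speed $v'$ close to $v$, and $|P_v-P_{v'}|\le C|v-v'|$. Apply Proposition \ref{mono} on this segment with
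\begin{equation}\label{width}
\la(t)=\min_{i=1,2}\big(\la_i^{3/2}+|t-t_i|\big)^{2/3}.
\end{equation}
The error is $O(\la_1^{-1/2}+\la_2^{-1/2})$, so $L^-\ge L^+$.

\emph{Step 4. The case $v=1$.} By definition, $L^+\le\Gamma(1)$. Let $c>1$ be regular and close to $1$. From a point $(t,y)$ with $y/t\to1$, follow the ray of speed $2-c$ back to the time $t/2$. The ratio of position to time at the end point tends to $c$. Proposition \ref{mono}, with the width \eqref{width}, and \eqref{reg2} give $L^-\ge\Gamma(s(c))-C(c-1)$, where $C$ does not depend on $c$. Letting $c\to1$ completes the proof.
\end{proof}

\section{Classification of the limit solutions}\label{S5}
A \emph{limit solution at speed $v$} is a weak limit $\tilde u$ of $u_k=u(t_k+\cdot,x_k+\cdot)$, where $t_k\to+\infty$ and $x_k/t_k\to v$.

\subsection{The radiation zone and the sound line}

\begin{proposition}\label{sub}
If $v_*<v\le1$, every limit solution at speed $v$ is zero.
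\end{proposition}

\begin{proof}
We use the variables of Section \ref{S22}, and we replace $x$ by $x-\nu t$, so that the rays are vertical. All densities, and the set $\cA$, refer to $\tilde u$. For $R\ge1$ let
\[
B_R(t_0,x_0)=\{|t-t_0|\le R,\ |x-x_0|\le R^{2/3}\}.
\]
The idea is that each point of $\cA$ causes dissipation at every scale $R$. This will make the term on $\cA$ in Lemma \ref{refined} negligible.

\emph{Step 1. Two inherited estimates.} Apply Proposition \ref{mono} to $u_k$ on $|t-t_0|\le T$, along $x=x_0$, with $\la=(R+|t-t_0|)^{2/3}$. Let $k\to\infty$ and then $T\to\infty$. By \eqref{star}, the increment of $P_v$ tends to zero. The error is $O(R^{-1/3})$, and $g\ge\gamma R^{-2/3}$ on $B_R(t_0,x_0)$. By weak lower semicontinuity, every box satisfies
\begin{equation}\label{morrey}
\iint_{B_R}D\le CR^{1/3}.
\end{equation}
Since $D\ge\gamma$ on $\cA$, we also have $|\cA\cap B_R|\le CR^{1/3}$.

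From now on, $g$ is the weight along $x=0$ with $\la=(\Lambda^2+|t|)^{1/2}$. The same limiting argument applies to Lemma \ref{refined}, because $\limsup\mathbf 1_{\cA(u_k)}\le\mathbf 1_\cA$. It gives
\begin{equation}\label{second}
\iint_{\R^2}gD\le C\mathsf a+C\Lambda^{-2},\qquad\text{where }\mathsf a=\iint_\cA g .
\end{equation}
Both sides are finite. Indeed, by \eqref{morrey}, the strip $R\le|t|\le2R$ contributes $O(R^{1/3-1/2})$ for large $R$.

\emph{Step 2. A lower bound.} We claim that there is $R_0$ such that
\begin{equation}\label{lower}
\iint_{B_R(t_0,x_0)}\sqrt D\ge\gamma R\qquad\text{for all }(t_0,x_0)\in\cA,\ R\ge R_0 .
\end{equation}
At a point of $\cA$ we have $K*n\ge\gamma$. Let $\chi$ be a cutoff equal to $1$ for $|x-x_0|\le\frac12R^{2/3}$ and supported in $|x-x_0|\le R^{2/3}$. For $R$ large, $\int\chi n(t_0)\ge\gamma$. By \eqref{CS} with $\phi=\chi_x$, and by \eqref{morrey}, the variation of $\int\chi n$ for $|t-t_0|\le\ep R$ is at most
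\[
CR^{-2/3}(\ep R)^{1/2}R^{1/6}+CR^{-1/3}=C\sqrt\ep+CR^{-1/3}.
\]
Fixing $\ep$ small, we get $\iint_{B_R}n\ge\gamma R$. Since $n\le C(\sqrt D+D)$, estimate \eqref{lower} follows from \eqref{morrey}.

\emph{Step 3. Summation over scales.} Let $R_i=2^iR_0$ for $1\le i\le M$, and let $\Lambda\ge R_M$. Since $|\nabla_{t,x}\log g|\le C/\Lambda$, the weight $g$ varies by a bounded factor on each box $B_{R_i}$. Set
\[
H_i(t,x)=R_i^{-1}\,|\cA\cap B_{R_i}(t,x)|,\qquad H=\sum_{i\le M}H_i .
\]
By Step 1, Fubini's theorem and \eqref{lower},
\[
H_i\le CR_i^{-2/3},\qquad\iint gH_i\le CR_i^{2/3}\mathsf a,\qquad\iint g\sqrt D\,H_i\ge\gamma\,\mathsf a .
\]
The first two bounds give $\iint gH^2\le C\mathsf a\sum_{i\le i'}(R_i/R_{i'})^{2/3}\le CM\mathsf a$. The third bound and the Cauchy--Schwarz inequality then give
\[
\gamma M\mathsf a\le\Big(\iint gD\Big)^{1/2}(CM\mathsf a)^{1/2},\qquad\text{so}\qquad\mathsf a\le\frac CM\iint gD .
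\]
Fix $M$ large. Then \eqref{second} yields $\iint\Lambda gD\le C/\Lambda$ for all large $\Lambda$. As $\Lambda\to\infty$, $\Lambda g\to\psi'(0)$ pointwise. By Fatou's lemma $D=0$, and so $\tilde u=0$.
\end{proof}

\subsection{The soliton zone}

\begin{proposition}\label{super}
If $c>1$, every nonzero limit solution at speed $c$ is a soliton $\varphi_c(x-ct-x_0)$.
\end{proposition}

\begin{proof}
Along a subsequence, $\frac12(\pd_xu_k(t)-\pd_x\tilde u(t))^2dx$ converges vaguely to a finite measure $\mathfrak m\ge0$. By the second equation of \eqref{ode}, $\mathfrak m$ does not depend on $t$. Let $s=s(c)$. Apply \eqref{star} at two positions, subtract, let $k\to\infty$, and then send one position to $\pm\infty$. For $\phi=\psi((x-y)/\la)$, and also for $\phi=1-\psi((x-y)/\la)$, we obtain
\begin{equation}\label{inherit}
\int\phi\,(e-sn)(\tilde u(t))\,dx-s\int\phi\,d\mathfrak m\longrightarrow0\quad\text{as }\la\to\infty,\text{ uniformly in }(t,y).
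\end{equation}
We now apply Proposition \ref{limits} to the solution $\tilde u$. Accordingly, $\cC$, $A$, $N$ and $E$ refer to $\tilde u$.

The second choice of $\phi$ shows that $\se-s\,\sn\le E-sN$ on $\cC$. Since $\sn\le N$, for $1<\sigma<c$ the unique maximizer is $A(\sigma)=(N,E)$.

For regular $\sigma>c$, take the first choice of $\phi$ with $y=\sigma t$ and $t\to+\infty$. The term in $\mathfrak m$ disappears, so $\se(\sigma)=s\,\sn(\sigma)$. On the other hand $\se(\sigma)\ge s(\sigma)\sn(\sigma)$, because $(0,0)\in\cC$. Hence $\sn(\sigma)=0$.

By \eqref{reg}, property \eqref{travel} holds for $\tilde u$ as $t\to+\infty$. Since \eqref{inherit} is symmetric under $(t,x)\mapsto(-t,-x)$, it also holds as $t\to-\infty$. Proposition \ref{liouville} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{th}}\label{S6}

\emph{1. Extraction of the solitons.} Fix a regular $\sigma>1$ and a sequence $t_k\to+\infty$. Since $|e|\le Cn$, we have $\sn(c)=0$ for large $c$. After passing to a subsequence, we claim that
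\[
u(t_k)=\sum_{j=1}^M\varphi_{c_j}(\cdot-x_{j,k})+r_k,\qquad\|r_k\|_{L^\infty(x>\sigma t_k)}\to0,
\]
where $x_{j,k}/t_k\to c_j>\sigma$, $|x_{i,k}-x_{j,k}|\to\infty$ for $i\ne j$, and $r_k(x_{j,k}+\cdot)\rightharpoonup0$.

Indeed, suppose that the current remainder does not tend to zero at some points $x_k>\sigma t_k$. These points move away from the previous $x_{j,k}$, and $x_k/t_k$ is bounded. So they produce a nonzero limit solution, which is a soliton by Proposition \ref{super}. Its speed is not $\sigma$, since $\sigma$ is regular. Each such soliton takes at least $N(\varphi_\sigma)$ from $N(u)$, so the process stops.

\emph{2. Convergence in $H^1$.} Let $\sigma\le a<b$ be regular. By \eqref{reg} and the maximality of $A(a)$,
\[
\lim_{t\to+\infty}\int_{at<x<bt}(e-s(a)n)\ge0 .
\]
The solitons and $r_k$ decouple in this integral, and $e(r_k)\le(1+o(1))\,n(r_k)$ there. Using \eqref{defs}, we find
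\[
(s(\sigma)-1)\limsup_{k\to\infty}\int_{at_k<x<bt_k}n(r_k)\le(s(b)-s(a))\sum_{a<c_j<b}N(\varphi_{c_j}).
\]
Summing over finer and finer partitions gives $\|r_k\|_{H^1(x>\sigma t_k)}\to0$.

It follows that $\sn(a)=\sum_{c_j>a}N(\varphi_{c_j})$ for all regular $a\ge\sigma$. So the speeds and their multiplicities are determined by $u$, independently of the sequence $t_k$. As $\sigma\downarrow1$, they form a nonincreasing sequence $(c_j)$, which is finite or tends to $1$. Since $t_k$ was arbitrary, \eqref{main2} holds for regular $\sigma$, with ordered positions $\rho_j(t)$ having the stated properties. The positions obtained for two values of $\sigma$ differ by $o(1)$, so one choice of $\rho_j$ serves for all $\sigma$. Any other $\sigma$ different from the $c_j$ is handled by taking a slightly smaller regular one.

\emph{3. Uniform convergence.} Let $v_*<v\le1<\sigma$. By Propositions \ref{sub} and \ref{super}, every limit solution at a speed in $[v,\sigma]$ has amplitude at most $\frac32(\sigma-1)$. Therefore
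\[
\limsup_{t\to+\infty}\ \sup_{vt\le x\le\sigma t}|u(t,x)|\le\tfrac32(\sigma-1).
\]
Combine this with \eqref{main2} and let $\sigma\downarrow1$. For each finite $M\le J$, we obtain
\[
\limsup_{t\to+\infty}\Big\|u(t)-\sum_{j\le M}\varphi_{c_j}(\cdot-\rho_j(t))\Big\|_{L^\infty(x>vt)}\le\tfrac32(c_{M+1}-1),
\]
with the convention $c_{J+1}=1$. If $J<\infty$, this is \eqref{main1}. If $J=\infty$, a diagonal argument with $M\to\infty$ and $v\downarrow v_*$ gives $J(t)$. \qed

\appendix

\section{Appendix -- Proof of Claim \ref{large}}\label{SA}
Recall that $u,z,p,p_x$ are bounded. We first take $L=\infty$. Let
\[
q=z-p_x=(1+\ka)u+u^2,\qquad r=\zeta-\tfrac4{3\alpha}u^2,\qquad\mu=\tfrac23-\tfrac{16}{9\alpha}-\tfrac\theta3 .
\]
By \eqref{frame},
\begin{align*}
2n\zeta-2uf-u_x^2p_x&=qu_x^2-u^2p_x-\tfrac13u^4,\\
I&=\alpha\zeta^2-\tfrac83u^2\zeta+\tfrac23u^4+(1-\ka)\zeta_x^2+\tfrac23u^2p_x .
\end{align*}
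With $S=(\theta-\frac23)u^2p$, the quantity $R$ therefore equals
\begin{align}
R_0&=\alpha r^2+\mu u^4+\big[(1-\ka)\zeta_x^2-\theta(1+\ka)uu_x\zeta_x+\theta u^2u_x^2\big]-(\tfrac43-\alpha\theta)uu_xp\label{R1}\\
&=\alpha r^2+\mu u^4+Au_x^2-2Bu_xp+(1-\ka)p^2,\label{R2}
\end{align}
where $A=1-\ka+\theta q$ and $B=1-\ka+(\frac23-\theta)u$. In each case below,
\begin{equation}\label{A0}
A_0:=1-\ka-\tfrac\theta4(1+\ka)^2>0 .
\end{equation}
Then $A\ge A_0$, and the bracket in \eqref{R1} is positive definite in $(\zeta_x,uu_x)$. For $\theta=\frac4{3\alpha}$, condition \eqref{A0} is exactly $\ka<\sqrt3-1$.

\medskip
\emph{Case $\ka=0$.} Take $\theta=1$. Then $R_0-\frac56(u^2p)_x$ is the sum of the bracket and of $3\zeta^2-\frac72u^2\zeta+\frac76u^4$, which is positive definite in $(\zeta,u^2)$.

\medskip
\emph{Case $\frac12\le\ka<\sqrt3-1$.} Take $\theta=\frac4{3\alpha}$. The last term of \eqref{R1} vanishes, and $\mu=\frac23-\frac{20}{9\alpha}>0$.

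\medskip
\emph{Case $0<\ka<\frac12$.} Take $\theta=\frac{2(1+2\ka)}{3\alpha}\in[\frac29,\frac4{3\alpha}]$, so that $\mu=\frac{2\ka}{9\alpha}>0$. By \eqref{R2},
\[
R_0=\alpha r^2+\mu u^4+A\Big(u_x-\frac BAp\Big)^2+\Psi p^2,\qquad\Psi=\frac{-\frac23(1-\ka)(1-2\ka)u+\Delta_0u^2}A ,
\]
where $9\alpha^2\Delta_0=6\alpha(1-\ka)(1+2\ka)-(4-2\ka)^2\ge18-16>0$. Hence $\Psi\ge(1-2\ka)\Psi_0$, with
\[
\Psi_0=-\frac{6u}{9+2u+2u^2}\ \ (u\ge0),\qquad\Psi_0=-\tfrac23u\ \ (-1\le u\le0),\qquad\Psi_0=0\ \ (u<-1).
\]
We construct below a $C^1$ function $\Sigma(z,p)=O(z^2+p^2)$ such that
\begin{equation}\label{Y}
Y:=3r^2+\Psi_0p^2+\pd_x\Sigma\ge0 .
\end{equation}
Adding $(1-2\ka)\Sigma$ to $S$, we then get $R\ge7\ka r^2+\mu u^4+A(u_x-Bp/A)^2$. Since $u_x-Bp/A=-\zeta_x+O(|up|)$, the required bounds follow.

Let $\xi_0=-\frac53(z+3\ka)$ and $\xi_1=\max(\xi_0,0)$. Define $\xi\ge\xi_1$, $X$, $d$ and $\Sigma$ by
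\[
p^2=Xd,\qquad X=\xi^2,\qquad d=z+3\ka+\tfrac35\xi=\tfrac35(\xi-\xi_0),\qquad\Sigma=-2\int_0^pX(z,p')\,dp' .
\]
For $p>0$, an integration by parts gives
\[
\Sigma=-2pX+4\int_{\xi_1}^\xi\tau^2\sqrt{\tfrac35(\tau-\xi_0)}\,d\tau,\qquad\text{so}\qquad\Sigma_z=\int_{\xi_1}^\xi\frac{2\tau^2\,d\tau}{\sqrt{\frac35(\tau-\xi_0)}} .
\]
Thus $\Sigma$ is $C^1$, odd in $p$, and $O(|p|^3)$ near the origin. If $\xi_0\le0$, bound the denominator by $\sqrt d$. If $\xi_0>0$, substitute $\tau=\xi_0+(\xi-\xi_0)y^2\ge\xi y^2$. This yields
\[
p\Sigma_z\ge\tfrac23X^2\quad(\xi_0\le0),\qquad p\Sigma_z\ge\tfrac45X\xi(\xi-\xi_0)\quad(\xi_0>0).
\]
Let $b=1-\frac4{3\alpha}\in[\frac59,1)$. Then $p_x=r-\ka u-bu^2$ and $z=r+u+(1-b)u^2$, and
\[
Y=3r^2-2rX+p\Sigma_z+X(d\Psi_0+2\ka u+2bu^2).
\]

(a) Suppose $\xi_0\le0$. Substituting the values of $d$ and $z$,
\[
Y\ge3r^2-(2-\Psi_0)rX+\tfrac23X^2+X(V+\tfrac35\xi\Psi_0),
\]
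where $V=(u+(1-b)u^2+3\ka)\Psi_0+2\ka u+2bu^2$. If $u\le0$, then $0\le\Psi_0\le\frac23$ and $V\ge0$. If $u>0$, then
\[
|\Psi_0|\le\min(\tfrac23u,\tfrac35),\qquad(u+\tfrac49u^2)|\Psi_0|\le\tfrac{19}{27}u^2 .
\]
So $V\ge\frac{11}{27}u^2\ge\frac25u^2$, and $V+\frac35\xi\Psi_0\ge\frac25(u^2-\xi u)\ge-\frac1{10}X$. For either sign of $u$,
\[
Y\ge3r^2-\tfrac{13}5|r|X+\tfrac{17}{30}X^2\ge0,\qquad\text{since }\tfrac{169}{25}<\tfrac{34}5 .
\]

(b) Suppose $\xi_0>0$ and $r\ge0$. Then $u\le z=-3\ka-\frac35\xi_0$. So $\Psi_0\ge0$ and $2\ka u+2bu^2\ge\frac25\xi_0^2$, and
\[
Y\ge X\big(-\tfrac13\xi^2+\tfrac45\xi(\xi-\xi_0)+\tfrac25\xi_0^2\big)\ge\tfrac1{15}X^2 .
\]

(c) Suppose $\xi_0>0$ and $r<0$. Then
\[
Y\ge X\big(2|r|+d^2+d\Psi_0+2\ka u+2bu^2\big).
\]
This is nonnegative if $u\ge0$, because $\Psi_0\ge-\frac23u$. It is nonnegative if $u\le-2\ka$, because $b\ge\frac12$. Finally, if $-2\ka<u<0$, then $r\le z-u<-\ka$, so $|r|\ge\ka|u|$. This proves \eqref{Y}.

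\medskip
\emph{Truncation.} In all three cases, $R=Au_x^2+O(1+|u_x|)$ when $L=\infty$. A finite $L$ changes $R$ only where $|u_x|>L$. There, since $A+\theta p_x=1-\ka+\theta z\ge A_0$,
\[
R=AL^2+(A+\theta p_x)(u_x^2-L^2)+O(1+|u_x|)\ge A_0u_x^2-C(1+|u_x|).
\]
For $L$ large, this is at least $\gamma D$. All constants above are locally uniform for $\ka\in(0,\sqrt3-1)$. \qed

\section{Appendix -- Proof of Claim \ref{small}}\label{SB}
For any $C^1$ function $S(z,p)$ we have $I+\pd_xS\ge(1-\ka)\zeta_x^2-C$, which is enough on $\cA$. So we may assume that $u,z,p$, and hence $\zeta$, are small.

\medskip
\emph{Case $\ka>0$.} Give $z,p$ weight one and $\zeta$ weight two. Polynomial terms of weight at least five are $o(D)$ as $\delta_*\to0$. Let
\[
\varpi=p/\sqrt\ka,\qquad S_1=-\tfrac23z^2p-\tfrac4{9\ka}p^3,\qquad\Pi=(2-\ka)z^2+(1+\ka)\varpi^2 .
\]
Using $u=z-\zeta$ and \eqref{frame}, the cubic terms cancel and
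\[
I+\pd_xS_1=\alpha\Big(\zeta-\frac{2\Pi}{3\alpha}\Big)^2+(1-\ka)\zeta_x^2+V+o(D),\qquad V=\tfrac23z^2(z^2+2\varpi^2)-\tfrac4{9\alpha}\Pi^2 .
\]
The mean of $V$ on the circle $z^2+\varpi^2=1$ is
\[
\bar V=\tfrac5{12}-\tfrac4{9\alpha}\Big(\tfrac94+\tfrac12(\tfrac12-\ka)^2\Big)\ge\tfrac7{108}.
\]
The field $p\,\pd_z-\ka z\,\pd_p$ generates the rotations of $(z,\varpi)$. So there is a homogeneous quartic polynomial $S_2(z,p)$ with
\[
V+(p\,\pd_z-\ka z\,\pd_p)S_2=\bar V(z^2+\varpi^2)^2 .
\]
Since $\pd_xS_2=(p\,\pd_z-\ka z\,\pd_p)S_2+o(D)$, we can take $S=S_1+S_2$.

\medskip
\emph{Case $\ka=0$.} Here $I=3p_x^2+4u^2p_x+u^4+\zeta_x^2$, and replacing $u^2$ by $z^2$ costs $o(D)$. Let
\[
m=|p|^{2/3},\qquad S=p\big(-z^2+\tfrac43zm-\tfrac53m^2\big),\qquad\Pi=27z^2+20zm-35m^2 .
\]
Then
\[
I+\pd_xS=3\Big(p_x+\frac\Pi{54}\Big)^2+\zeta_x^2+V+o(D),\qquad V=z^4-2zm^3+\tfrac43m^4-\frac{\Pi^2}{972}.
\]
The form $V$ is positive definite, since
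\[
972\,V=(15z^2-35zm+8m^2)^2+z^2(18z^2-30zm+14m^2)+m^2(11z^2+16zm+7m^2).
\]
As $\zeta=p_x+u^2$, we obtain $I+\pd_xS\ge\gamma\tilde D$. Finally $|S|\le C(z^4+m^4)^{7/8}\le C\tilde D^{3/4}$, because $z$ and $p$ are bounded. \qed

\end{document}
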